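# Almost all hyperelliptic curves with three rational Weierstrass points have no other rational points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $g\ge3$, and order by height the hyperelliptic curves of genus $g$ over $\mathbb Q$ with three marked rational Weierstrass points. We prove that 100% of them have no other rational point. We also prove, for every $g\ge2$, that the Jacobians of the curves with two marked rational Weierstrass points have 2-Selmer groups of bounded average size, and hence bounded average rank.

## 1. Introduction

For $f=x^m+a_1x^{m-1}+\dots+a_m\in\mathbb Z[x]$, put $H(f)=\max|a_i|^{1/i}$.

### Previous results

In a fixed genus $g\geq 2$, one expects 100% of hyperelliptic curves with given marked points to have only the obvious rational points. For one marked Weierstrass point, see Bhargava–Gross [BG, §1] and Poonen–Stoll [PS, Remark 10.11]. The known lower bounds for the density tend to 1 only as $g\to\infty$:

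- With one marked Weierstrass point, the lower density is positive for $g\ge3$ and is $1-O(g2^{-g})$ (Poonen–Stoll [PS], using [BG]).
- With one marked non-Weierstrass point, it is $1-O(g2^{-g})$ (Shankar–Wang [SW]).
- With no marked point, it is $1-o(2^{-g})$ (Bhargava [Bh]).

Laga–Thorne [LT] reach density one in fixed genus, but exclude only points of small height.

The average size of the 2-Selmer group is known to be bounded for the families in [BG], [SW] and [Sh]. Oller [O] studied the curves $y^2=xf(x)$, which have two marked Weierstrass points. He estimated Selmer groups of isogenies through which multiplication by 2 factors. Some have unbounded average size, and his results bound the average rank up to height $X$ only by $O(\log\log X)$. The general upper bounds of Koymans–Smith [KS] require a constant Galois module, so they do not apply to the 2-torsion in that family.

### New results

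A hyperelliptic curve of genus $g$ with three marked rational Weierstrass points has an equation
$$y^2=x(x-u)f(x),\qquad u\in\mathbb Z,\quad f\in\mathbb Z[x]\text{ monic of degree }2g-1,\tag{1}$$
with separable right side. We order these equations by $\max(|u|,H(f))$. This is within constant factors of the height $H(x(x-u)f)$ used in [PS], so the two heights give the same sets of density zero.

**Theorem A.** *For every $g\ge3$, 100% of the curves (1) have exactly three rational points, namely $\infty$, $(0,0)$ and $(u,0)$.*

To my knowledge, this is the first density-one theorem of its kind for a height-ordered family of pointed curves that dominates the hyperelliptic moduli space. It is enough to let two branch points move.

**Theorem B.** *Let $f\in\mathbb Z[x]$ be irreducible of odd degree at least 5. For all but $o(X^2)$ integer pairs $(s,t)\in[-X,X]^2$, the only rational solutions of*
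$$y^2=(x-s)(x-t)f(x)\tag{2}$$
*are $(s,0)$ and $(t,0)$.*

For Oller's family we prove the following.

**Theorem C.** *Let $g\ge2$. Order the smooth curves $y^2=xf(x)$, with $f\in\mathbb Z[x]$ monic of degree $2g$, by $H(f)$. The 2-Selmer groups of their Jacobians have bounded average size. In particular, the average Mordell–Weil rank is bounded.*

For Oller's isogeny $\psi$ one has $\#\mathrm{Sel}_\psi\le2\,\#\mathrm{Sel}_2$. So Theorem C also settles the first-moment case of the question in the last remark of [O].

I do not prove the density-one statement for fewer than three marked points, or in genus 2. I also do not determine the average in Theorem C.

### Method

A rational point on (2) selects some of the prime factors of $f(s)$, $f(t)$ and $s-t$. The selection obeys quadratic residue conditions.

Suppose it includes large prime factors of both $f(s)$ and $f(t)$. A bilinear estimate in $s,t$ then shows that the conditions behave randomly. The average number of surviving selections is a negative power of $\log X$.

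Suppose instead that it includes no large prime factor of, say, $f(t)$. This case and its mirror image contain the descent classes of the known points, which no local condition can remove. Here, for fixed $s$, the point lies over one of $X^{o(1)}$ curves that do not depend on $t$. Uniform Mordell–Lang then shows that few $t$ occur.

The character expansion follows Heath-Brown [HB], and separating primes by size is familiar from [KS]. Lemma 9 uses Linnik's device of raising a short sum to a high power; see [DK].

Besides textbook results, we use the following three theorems.

**(DGH)** [DGH, Theorem 1.1]. A curve of genus at least 2 over $\mathbb Q$, with Jacobian of rank $r$, has at most $c^{1+r}$ rational points, where $c$ depends only on the genus.

**(BGP)** [BGP]. Any $N$ consecutive terms of a nonconstant arithmetic progression of integers include at most $N^{2/3+o(1)}$ squares, uniformly in the progression.

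**(BG)** [BG, Theorem 2.1 and §8]. There is an integer $N_g\ge1$ with the following property. Let $F\in\mathbb Z[x]$ be monic and separable of degree $2g+1$, with all roots divisible by $N_g$. Write $\mathbb Q[x]/(F)=\mathbb Q[\theta]$. If $\alpha\in\mathbb Q[\theta]^\times$ represents a 2-Selmer class of the Jacobian of $y^2=F(x)$, then the form $\mathrm{Tr}(\alpha\lambda\mu/F'(\theta))$ has a self-dual $\theta$-stable lattice. Moreover, it is isometric to $V=\mathbb H^g\perp\langle1\rangle$, where $\mathbb H$ is the hyperbolic plane.

The factor $N_g$ absorbs the normalizations of [BG] concerning the trace and the prime 2.

## 2. Counting pairs of symmetric matrices

We prove Theorem C and a class group bound needed for Theorem A. We use the pairs of matrices studied in [O, §§5–6], a discrete form of Bhargava's averaging method, and the Euclidean norm used in [LT].

Let $m\ge3$ and $D=m(m+1)/2$. In this section $f$ runs over the monic separable integer polynomials of degree $m$ with $f(0)\ne0$ and $H(f)\le X$. There are $\asymp X^D$ of them. Put $K=\mathbb Q[x]/(f)=\mathbb Q[\theta]$.

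Choose a representative $\beta$ of each class in $K^\times/K^{\times2}$, and put $\langle\lambda,\mu\rangle_\beta=\mathrm{Tr}(\beta\lambda\mu)$. Call $(f,\beta)$ *integral* if some lattice $\Lambda\subset K$ satisfies
$$\theta\Lambda^\vee\subset\Lambda\subset\Lambda^\vee.$$
A basis $(e_i)$ of $\Lambda$, with dual basis $(e_i^*)$, then gives symmetric integer matrices
$$A=(\langle e_i,e_j\rangle_\beta),\qquad C=(\langle\theta e_i^*,e_j^*\rangle_\beta).$$
The product $CA$ is the matrix of $\theta$. Any linear map commuting with $\theta$ is multiplication by an element of $K$. Hence $(A,C)$ determines $(f,\beta)$, and at most $2^m$ bases give the same pair.

For integers $c_1\le\dots\le c_m$, write $\sigma_{ij}=c_i+c_j$ and $i'=m+1-i$.

**Lemma 1.** *There is an integer $h=\log_2X+O(1)$ with the following property. To each $(f,\beta,\Lambda)$ as above one can attach a vector $c$, with $2\sum c_i=\log_2|\det A|+O(1)$, such that the bases of $\Lambda$ give $\gg2^{\sum_{i<j}(c_j-c_i)}$ pairs in the box*
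$$\mathcal B(c):\qquad |A_{ij}|\le2^{\sigma_{ij}},\quad |C_{ij}|\le2^{h-\sigma_{ij}}.$$
*The vector $c$ satisfies*
$$0\le\sigma_{ii'}\le h\quad(1\le i\le m),\tag{3}$$
$$\sigma_{j,m-j}\ge0\quad\text{or}\quad\sigma_{j+1,j'}\le h\qquad(1\le j<m).\tag{4}$$

*Proof.* Give $K\otimes\mathbb R$ the norm $\|\lambda\|^2=\sum_{\iota:K\to\mathbb C}|\iota\beta||\iota\lambda|^2$. It is its own dual norm under $\langle\,,\rangle_\beta$, and $\Lambda$ has covolume $|\det A|^{1/2}$. Multiplication by $\theta$ has operator norm at most $2X$.

Take a reduced basis $(e_i)$, with lengths $\lambda_1\le\dots\le\lambda_m$. Consider the bases
$$e_j+\sum_{i<j}n_{ij}e_i,\qquad |n_{ij}|\le\lambda_j/\lambda_i.$$
In each, the $j$-th vector has length $O(\lambda_j)$. Since $\prod\lambda_j$ is comparable to the covolume, the $j$-th dual vector has length $O(1/\lambda_j)$. Thus $A_{ij}\ll\lambda_i\lambda_j$ and $C_{ij}\ll X/(\lambda_i\lambda_j)$. This gives the first assertion with $c_i=\log_2\lambda_i+O(1)$.

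If (3) fails, then $A$ or $C$ has a zero block whose side lengths sum to $m+1$, so it is singular. This is impossible.

If (4) fails, we may assume $j\le m/2$ by symmetry. Then $A_{kl}=0$ for $k\le j$, $l\le m-j$, and $C_{kl}=0$ for $k>j$, $l>m-j$. The span of the first $j$ basis vectors is therefore $\theta$-stable and totally isotropic. But the form is nondegenerate on every nonzero ideal of $K$. ∎

Define the integer
$$E(c)=\sum_{i<j}(c_j-c_i)-\sum_{i\le j}\operatorname{dist}(\sigma_{ij},[0,h]).$$
The box $\mathcal B(c)$ contains $\asymp X^D2^{\sum_{i<j}(c_j-c_i)-E(c)}$ integer pairs. So the number of $(f,\beta)$ attached to $c$ is
$$\ll X^D2^{-E(c)}.\tag{5}$$
If all the matrix pairs under consideration lie in a given subset of the box, we may multiply (5) by the relative size of that subset.

**Lemma 2.** *If $c$ satisfies (3) and (4), then $E(c)\ge0$. Among such vectors with $E(c)=E$, all but $O((1+E)^m)$ satisfy $c_m-c_1\le3E$.*

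*Proof.* Put $\gamma_j=c_{j+1}-c_j$. For $i\le j$ with $i+j\le m$, let $I_{ij}=[\sigma_{ij},\sigma_{i'j'}]$, and let $\mu_{ij}$ be the length of $I_{ij}\cap[0,h]$. The interval $I_{ij}$ contains $\sigma_{ii'}\in[0,h]$. So the distances of its endpoints from $[0,h]$ sum to $|I_{ij}|-\mu_{ij}$. Summing over these $(i,j)$, we also have
$$\sum|I_{ij}|=\sum_{k<l}(c_l-c_k)+\sum_{i\le m/2}(c_{i'}-c_i),\qquad c_{i'}-c_i=\sum_{j=i}^{m-i}\gamma_j.$$
It follows that
$$E(c)=\sum_{i\le j,\ i+j\le m}(\mu_{ij}-\gamma_j).$$

Now $I_{ij}$ contains $[\sigma_{j,m-j},\sigma_{j+1,j'}]$. By (4), one endpoint of this smaller interval lies in $[0,h]$. By (3), so do its points $\sigma_{jj'}$ and $\sigma_{j+1,m-j}$. Their distances from either endpoint are $\gamma_j$ and $\gamma_{m-j}$, in some order. Hence
$$\mu_{ij}\ge\max(\gamma_j,\gamma_{m-j}).$$
Every term of the sum is thus nonnegative, and so at most $E$.

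The inclusions $I_{1,m-1}\subset I_{1j}\subset I_{11}$ give
$$\gamma_1\le\mu_{1j}\le\gamma_j+E.$$
The interval $I_{11}$ has midpoint $\sigma_{1m}\in[0,h]$ and radius $c_m-c_1$. Therefore
$$\min(h,c_m-c_1)\le\mu_{11}\le\gamma_1+E.$$

If $c_m-c_1\le\gamma_1+E$, then $\gamma_2\le E$, so $\gamma_1\le2E$ and $c_m-c_1\le3E$.

Otherwise $h\le\gamma_1+E$, so $h-2E\le\gamma_j\le h$ for every $j$. Then (3) and (4) with $j=1$ put $\sigma_{1m}$ within $2E$ of $0$ or $h$. This leaves $O((1+E)^m)$ vectors. ∎

**Proposition 3.** *The sum of $\#\mathrm{Cl}(K)[2]$ over irreducible $f$ is $O(X^D)$.*

*Proof.* By Hecke's theorem, the class of the different $\mathfrak D$ is a square. So there are $\#\mathrm{Cl}(K)[2]$ classes of fractional ideals $\Lambda$ for which $\Lambda^2\mathfrak D=(\beta^{-1})$ is principal. They give distinct square classes $\beta$, and each $\Lambda$ is self-dual for $\langle\,,\rangle_\beta$.

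Thus $|\det A|=1$ and $\sum c_i=O(1)$. By Lemma 2, there are $O((1+E)^m)$ such vectors with $E(c)=E$. Now sum (5). ∎

*Proof of Theorem C.* Take $m=2g$. Rescaling $x$ by $N_g^2$ preserves the curve and multiplies the height by a constant. So we may apply (BG) to $F=xf$.

Here $\mathbb Q[x]/(F)=\mathbb Q\times K$. A Selmer class has square norm, so it is determined by its component $\alpha\in K^\times/K^{\times2}$. Put $\beta=\alpha/F'(\theta)$.

Let $\Lambda_1$ be the lattice given by (BG), and put $\Lambda=\Lambda_1\cap K$. Then $\Lambda^\vee$ is the projection of $\Lambda_1$ to $K$, and $\theta\Lambda^\vee=\theta\Lambda_1\subset\Lambda$. So $(f,\beta)$ is integral, and the form $A$ embeds rationally in $V$. The point $(0,0)$ has Selmer class $-\theta$. Applying (BG) to $-\theta\alpha$ shows that $-C$ also embeds in $V$.

Suppose an odd prime $p$ divides $\det A$ exactly once. Over $\mathbb Z_p$, write $A\cong A_0\perp\langle pv\rangle$ with $A_0$ unimodular. The complement of $A_0$ in $V\otimes\mathbb Q_p$ is $\langle pv,pv'\rangle$, with $v,v'$ units. Since $V$ is unimodular, Springer's theorem on residue forms makes this plane hyperbolic. Thus $(-1)^{g-1}\det A_0$ is a square.

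The symmetric matrices with $p\,\|\det A$ have density $1/p+O(p^{-2})$. Exactly half of them violate this condition, as one sees by scaling by a nonresidue, because $A_0$ has odd rank. The condition depends only on $A\bmod p^2$. By Selberg's sieve, the matrices that survive have proportion $O((1+n)^{-1/2})$ in any box with all sides at least $2^n$, $n\ge0$. The same holds for $-C$.

The exceptional vectors of Lemma 2 contribute $O(X^D)$ by (5). For the others, put $\sigma=\sigma_{1m}$. The sides of the box are at least $2^{\sigma-3E}$ for $A$, and at least $2^{h-\sigma-3E}$ for $C$. There are $O((1+E)^m)$ vectors with given $\sigma$ and $E$. Their total contribution is
$$\ll X^D\sum_{E\ge0}\frac{(1+E)^{m+1}}{2^E}\sum_{\sigma=0}^h\frac1{\sqrt{(1+\sigma)(1+h-\sigma)}}\ll X^D.\qquad∎$$

## 3. A uniform two-parameter theorem

From now on $m\ge5$ is odd and $X$ is large. Put $L=\log X$ and $\ell=\log L$. Fix a large integer $R$, depending only on $m$, and put $\eta=1/R$. Constants in $O(\eta)$ and $O(\eta\ell)$ depend only on $m$. Other implied constants may also depend on $R$.

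For $0\le i<R$, define the *band* of primes
$$B_i=\{p:\ L^{i\eta}<\log p\le L^{(i+1)\eta}\}.$$
Put $z_0=\exp(L^{2\eta})$ and $z_1=\exp(L^{1-\eta})$. A prime is *small* if $p\le z_0$, *medium* if $z_0<p\le z_1$, and *large* if $p>z_1$. The medium primes make up $B_2,\dots,B_{R-2}$.

Let $f$ be monic and irreducible of degree $m$, with $H(f)\le X$. Let $\Delta$ be its discriminant, $K=\mathbb Q(\theta)$ its root field, and $\rho(p)$ its number of roots modulo $p$. Call $f$ *admissible* if
$$\dim\mathrm{Cl}(K)[2]+\#\{p:p^2\mid\Delta\}\le\eta\ell,\tag{6}$$
$$\Big|\sum_{p\in B_i}\frac{\rho(p)}p-\eta\ell\Big|\le\frac{\eta^2\ell}2\qquad(0\le i<R).\tag{7}$$

Call $(s,t)$ *bad* if (2) has a rational solution with $y\ne0$.

**Theorem 4.** *Uniformly for admissible $f$, there are $o(X^2)$ bad integer pairs in $[-X,X]^2$.*

**Lemma 5.** *A fixed monic irreducible $f$ is admissible for large $X$. All but $o(X^D)$ monic $f$ of degree $m$ with $H(f)\le X$ are admissible.*

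*Proof.* The first claim follows from the prime ideal theorem. For the second, the reducible polynomials have density zero.

The proportion of $f$ with $p^2\mid\Delta$ is $O(p^{-2})$ for $p\le X^{1/2}$. A nonzero $\Delta$ has $O(1)$ larger prime factors. With Proposition 3, this shows that the left side of (6) has bounded mean. So (6) holds for almost all $f$.

In (7), the primes above $X^{1/10}$ contribute $O(1)$. The mean of $\rho(p)$ over monic polynomials modulo $p$ is 1. For $p,q\le X^{1/10}$, our polynomials are equidistributed modulo $pq$ with relative error $O(X^{-4/5})$. So the sum in (7) has mean $\eta\ell+O(1)$ and bounded variance. Apply Chebyshev's inequality. ∎

*Theorem 4 implies Theorems A and B.* Theorem B for monic $f$ is immediate. If $f$ has leading coefficient $a$, multiply (2) by the square $a^{m+1}$. This replaces $(s,t,f)$ by $(as,at,a^{m-1}f(x/a))$, which reduces to the monic case.

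For Theorem A, Theorem 4 and Lemma 5 show that $o(X^{D+2})$ triples $(s,t,f)$ of height $O(X)$ are bad. Each curve (1) of height at most $X$ having a point with $y\neq0$ gives the bad triples $(s,s+u,f(x-s))$ for $|s|\le X$. These triples are all distinct. So there are $o(X^{D+1})$ such curves, out of $\asymp X^{D+1}$. Finally, an irreducible $f$ gives no further point with $y=0$. ∎

It remains to prove Theorem 4. Fix an admissible $f$.

By (6) and Minkowski's bound, we can choose a set $S$ of at most $\eta\ell+1$ rational primes, each of size $X^{O(1)}$, such that:

- $S$ contains 2 and every $p$ with $p^2\mid\Delta$;
- the primes of $K$ above $S$ generate $\mathrm{Cl}(K)/2\mathrm{Cl}(K)$.

Every finite set of primes of $K$ not above $S$ is then the set of odd valuations, away from $S$, of some class in $K^\times/K^{\times2}$. The number of such classes is at most $2^{m(\#S+1)}\le L^{O(\eta)}$.

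Call an integer $s\in[-X,X]$ *typical* if:

- $f(s)$ has between $(\eta-\eta^2)\ell$ and $(\eta+\eta^2)\ell$ prime factors in each band;
- no non-small prime factor of $f(s)$ lies in $S$ or divides $\Delta$;
- no square of a medium prime divides $f(s)$.

Call a pair $(s,t)$ *typical* if $s,t$ are distinct and typical, no non-small prime divides two of $f(s),f(t),s-t$, and no square of a medium prime divides $s-t$.

**Lemma 6.** *All but $o(X^2)$ pairs are typical.*

*Proof.* The integer $f(s)$ has $O(1)$ prime factors above $X^{1/10}$. Turán's second-moment calculation shows that its number of prime factors in $B_i$ has mean $\sum_{p\in B_i}\rho(p)/p+O(1)$ and variance $O(\ell)$. This is uniform because $\rho(p)\le m$. With (7), it gives the first condition for almost all $s$.

For fixed $t$, there are $O(L)$ primes that lie in $S$ or divide $\Delta f(t)$. Each non-small one divides $(s-t)f(s)$ for $O(X/z_0)$ values of $s$. A common factor of $f(s)$ and $s-t$ also divides $f(t)$. Finally, a medium $p\nmid\Delta$ has $p^2\mid f(s)$ or $p^2\mid s-t$ for $O(X/p^2)$ values of $s$. All these exceptions total $O(XL/z_0)$. ∎

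For typical $s$, let $P(s)$ be the set of medium primes dividing $f(s)$. Then $\#P(s)\ge(1-4\eta)\ell$. The integer $f(s)$ has $O(\eta\ell)$ other prime factors, and at most $2\ell$ in all.

## 4. Descent

Write $\sim$ for equality modulo squares, and put $\pi_s=\theta-s$. Suppose $s$ is typical and $p\mid f(s)$ is non-small. Then $p$ is unramified in $K$. Exactly one prime above it divides $\pi_s$, namely the degree-one prime $(p,\pi_s)$.

A *marking* of a typical $s$ is a triple $\mathbf s=(s,\xi_s,\alpha_s)$ such that:

- $\xi_s$ is a squarefree divisor of $f(s)$, of either sign;
- $\alpha_s\in K^\times/K^{\times2}$ has even valuation at every prime that neither lies above $S$ nor divides $\pi_s$;
- $v_{(p,\pi_s)}(\alpha_s)\equiv v_p(\xi_s)\pmod2$ for every non-small $p\mid f(s)$.

There are at most $L^{O(\eta)}$ markings of $s$ for which $\xi_s$ has a prescribed set of medium prime factors. There are $L^{O(1)}$ markings of $s$ in all.

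For an unramified degree-one prime $\mathfrak p$ above a medium prime $p$, identify $K_{\mathfrak p}$ with $\mathbb Q_p$. Define a character of $K^\times/K^{\times2}$ by
$$\psi_{\mathfrak p}(p^nv)=\Big(\frac vp\Big)\qquad(v\in\mathbb Z_p^\times).$$

**Lemma 7.** *Let $(s,t)$ be typical, and let $(x_0,y_0)$ be a rational solution of (2) with $y_0\neq0$. There are markings $\mathbf s,\mathbf t$, an exponent $\varepsilon\in\{0,1\}$, and a squarefree $r\mid s-t$ with $|r|\le\sqrt{2X}$, such that $f(x_0)\sim\xi_s\xi_t$ and the following conditions hold.*

*For $p\in P(s)$ and $\mathfrak p=(p,\pi_s)$:*
$$\begin{aligned}
&\text{(E)}&&\psi_{\mathfrak p}(r\xi_s\alpha_s)\,\psi_{\mathfrak p}(\pi_t^{\varepsilon}\alpha_t)=1&&\text{if }p\nmid\xi_s,\\
&\text{(D1)}&&\psi_{\mathfrak p}(f'(s)\xi_s\alpha_s)\,\psi_{\mathfrak p}(\xi_t\alpha_t)=1&&\text{if }p\mid\xi_s,\\
&\text{(D2)}&&\psi_{\mathfrak p}(r)\,\psi_{\mathfrak p}(\pi_t^{1-\varepsilon}\xi_t)=1&&\text{if }p\mid\xi_s.
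\end{aligned}$$
*The same conditions hold for $p\in P(t)$, with $s,t$ exchanged and $r$ replaced by $(-1)^\varepsilon r$.*

*For every medium $p\mid s-t$ with $\big(\frac{f(s)}p\big)=-1$:*
$$\text{(Z)}\qquad\Big(\frac{\xi_s\xi_t}p\Big)=(-1)^{\varepsilon+v_p(r)}.$$

*Proof.* **The markings.** If $v_p(x_0)<0$, then it is even, because the right side of (2) is monic of odd degree. In that case $x_0-s$, $x_0-t$ and $x_0-\theta$ have even valuations above $p$.

If $v_p(x_0-s)$ is odd and $p\nmid f(s)$, then $f(x_0)$ is a unit at $p$. So $v_p(x_0-t)$ is odd, $p\mid s-t$, and $p\nmid f(t)$. The same holds with $s,t$ exchanged. Let $d$ be the product of these primes. Then
$$x_0-s\sim d\xi_s,\qquad x_0-t\sim d\xi_t,\qquad f(x_0)\sim\xi_s\xi_t,$$
for squarefree divisors $\xi_s\mid f(s)$ and $\xi_t\mid f(t)$.

Let $p\notin S$ and $x_0\in\mathbb Z_p$. The order $\mathbb Z_p[\theta]$ is maximal, and its quotient by $x_0-\theta$ is $\mathbb Z_p/f(x_0)$. So at most one prime above $p$ divides $x_0-\theta$, namely $(p,\theta-x_0)$, and the valuation there is $v_p(f(x_0))$. If this is odd, (2) forces $x_0\equiv s$ or $t\pmod p$.

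We can therefore write $x_0-\theta\sim\alpha_s\alpha_t$, where the odd valuations of $\alpha_s$ and $\alpha_t$ away from $S$ occur only at divisors of $\pi_s$ and $\pi_t$, respectively.

Let $p\mid f(s)$ be non-small, so that $p\nmid(s-t)f(t)$. If $x_0\equiv s\pmod p$, then $v_p(x_0-s)\equiv v_p(f(x_0))\pmod 2$. Otherwise $x_0-s$ and $x_0-\theta$ both have even valuation at $(p,\pi_s)$. Thus $\mathbf s$ is a marking, and likewise $\mathbf t$.

If $d\le\sqrt{2X}$, take $r=d$ and $\varepsilon=0$. Otherwise take $\varepsilon=1$, and let $r$ be the squarefree part of $(s-t)/d$. In both cases $d\sim r(s-t)^\varepsilon$.

**The conditions at $P(s)$.** Let $p\in P(s)$, and regard $\theta$ as an element of $K_{\mathfrak p}=\mathbb Q_p$. Then $v_p(\theta-s)=1$, and $s-t$ and $\pi_t$ are congruent units.

Suppose $x_0\equiv s\pmod p$. The valuations of $x_0-s$ and $x_0-\theta$ have the same parity and minimum 1. So $p\mid\xi_s$. We also have congruences of units
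$$f(x_0)/(x_0-\theta)\equiv f'(s),\qquad x_0-t\equiv s-t\pmod p.$$
They give (D1) and (D2).

In every other case $p\nmid\xi_s$ and $(x_0-s)/(x_0-\theta)\equiv1\pmod p$. This gives (E).

**The condition (Z).** Here $p\,\|\,s-t$, so $v_p(d)\equiv\varepsilon+v_p(r)\pmod2$. If $p\mid d$, then $\xi_s\xi_t\sim f(x_0)\equiv f(s)$ is a nonresidue. If $p\nmid d$, then $x_0-s$ and $x_0-t$ have even valuations. They cannot both be divisible by $p^2$, so neither is divisible by $p$. Their ratio is then $1$ modulo $p$, and $\xi_s\xi_t$ is a residue. ∎

Call a marking $\mathbf s$ *generic* if $\xi_s$ has a large prime factor, and *special* otherwise.

## 5. Special markings

**Proposition 8.** *At most $X^{5/3+o(1)}$ typical pairs have a point for which one of the markings in Lemma 7 is special.*

*Proof.* By symmetry, assume that $\mathbf t$ is special. Then $|\xi_t|\le z_1^{2\ell}=X^{o(1)}$.

Fix $s$. There are $X^{o(1)}$ possible values of $n=\xi_s\xi_t$, all of size $X^{O(1)}$, and this list does not depend on $t$. The number $x_0$ is the abscissa of a rational point on
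$$ny^2=f(x),$$
a curve of genus $(m-1)/2\ge2$.

The usual 2-descent embeds the Mordell–Weil group of its Jacobian, modulo 2, into the classes of $K^\times/K^{\times2}$ with even valuation away from $2n\Delta$. Writing $\omega$ for the number of distinct prime factors, the rank is therefore at most
$$m\big(\omega(2n\Delta)+1\big)+\dim\mathrm{Cl}(K)[2]\ll L/\ell.$$
By (DGH), each of these curves has $X^{o(1)}$ rational points. So there are $X^{o(1)}$ possible $x_0$ for the given $s$.

Fix one with $x_0\ne s$. As $t$ varies, the numbers $(x_0-s)f(x_0)(x_0-t)$ form a nonconstant arithmetic progression. Clear denominators by a square and apply (BGP). At most $X^{2/3+o(1)}$ values of $t$ give a square. Now sum over $x_0$ and $s$. ∎

## 6. A large-values estimate

Put $\delta=\exp(-\ell^2)$, which is smaller than every fixed negative power of $L$.

Let $\mathcal A$ be the set of classes in $K^\times/K^{\times2}$ that, for some typical $t$, have even valuation away from $S$ and the primes dividing $f(t)$. Then $\#\mathcal A\le XL^{O(1)}$. Each class in $\mathcal A$ has odd valuations above only $O(\ell)$ rational primes.

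**Lemma 9.** *Let $2\le i\le R-2$. Let $\mathfrak p$ run over the unramified degree-one primes above the primes $p\in B_i$, and let $|a_{\mathfrak p}|\le1$. Then*
$$\Big|\sum_{\mathfrak p}\frac{a_{\mathfrak p}\psi_{\mathfrak p}(\beta)}p\Big|\le\delta$$
*for all but at most $\exp(L^{1-i\eta+\eta/2})$ classes $\beta\in\mathcal A$.*

*Proof.* Let $\chi_\beta$ be the primitive Hecke character of $K(\sqrt\beta)/K$. The number $Q=\exp(L\ell^2)$ exceeds $\#\mathcal A$, the absolute discriminant of $K$, and the norms of all the conductors.

For $\beta\ne\beta'$, the character $\chi_\beta\chi_{\beta'}$ is nonprincipal. Mellin inversion and the convexity bound on the critical line give
$$\sum_{\mathfrak a}\chi_\beta(\mathfrak a)\chi_{\beta'}(\mathfrak a)e^{-\mathrm N\mathfrak a/N}\ll Q^{O(1)}N^{1/2},$$
with constants depending only on $m$. For $\beta=\beta'$ the sum is $O(N(\log N)^m)$, since the number of ideals of given norm is bounded by the $m$-fold divisor function.

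The Halász–Montgomery inequality bounds a large sieve constant by the largest absolute row sum of this Gram matrix. So there is $C_0=C_0(m)$ such that, for $N\ge Q^{C_0}$,
$$\sum_{\beta\in\mathcal A}\Big|\sum_{\mathrm N\mathfrak a\le N}b_{\mathfrak a}\chi_\beta(\mathfrak a)\Big|^2\ll N(\log N)^m\sum|b_{\mathfrak a}|^2.\tag{8}$$

We have $\psi_{\mathfrak p}(\beta)=\chi_\beta(\mathfrak p)$ unless $v_{\mathfrak p}(\beta)$ is odd. So replacing $\psi$ by $\chi$ changes the sum in the lemma by $O(\ell/z_0)=o(\delta)$.

Cover $B_i$ by $O(L)$ intervals $(P,2P]$ with $\log P\ge L^{i\eta}$. For each exceptional $\beta$, one of these intervals satisfies
$$|T(\beta)|\ge\delta^2P,\qquad T(\beta)=\sum_{P<p\le2P}\frac Pp\,a_{\mathfrak p}\chi_\beta(\mathfrak p).$$

Let $n$ be least with $P^n\ge Q^{C_0}$, so that $n\ll L^{1-i\eta}\ell^2$. Put $N=(2P)^n$ and write $T(\beta)^n=\sum b_{\mathfrak a}\chi_\beta(\mathfrak a)$. Then $|b_{\mathfrak a}|\le n!$ and $\sum|b_{\mathfrak a}|\le(mP)^n$. By (8), the number of $\beta$ with $|T(\beta)|\ge\delta^2P$ is
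$$\ll\frac{N(\log N)^m\,n!\,(mP)^n}{(\delta^2P)^{2n}}\le(\log N)^m(2mn\delta^{-4})^n=\exp\big(O(L^{1-i\eta}\ell^4)\big).$$
Summing over the intervals proves the lemma. ∎

## 7. Generic markings

**Proposition 10.** *The number of typical pairs having a point for which both markings in Lemma 7 are generic is*
$$\ll X^2L^{1/2-2\log(4/3)+O(\eta)}.$$

Since $2\log(4/3)>0.575$, this is $o(X^2)$ once $R$ is large enough. With Lemma 6 and Proposition 8, it proves Theorem 4.

### 7.1. A majorant

We discard some conditions of Lemma 7, so that Lemma 9 applies to all those that remain.

For a marking $\mathbf s$, let $q(\mathbf s)$ be the largest prime of $P(s)$ that does not divide $\xi_s$. Let $j(\mathbf s)$ be the index of its band. If there is no such prime, put $j(\mathbf s)=1$.

Given $\mathbf s$ and $\mathbf t$, call $p\in P(s)\cap B_i$ *strong* if $i+j(\mathbf t)\ge R+1$, and *weak* otherwise. At the primes of $P(s)$, we retain:

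- (D1) at every $p\mid\xi_s$;
- (D2) at every strong $p\mid\xi_s$;
- (E) at every strong $p\nmid\xi_s$, except $p=q(\mathbf s)$.

We do the same at $P(t)$, with the roles exchanged.

Each retained condition says that some sign $\chi$ equals 1. Let $W$ be the product of the factors $(1+\chi)/2$. Let $w$ be the product obtained by replacing each factor by $1/2$. Let $Z$ be the indicator that all the conditions (Z) hold.

The number in Proposition 10 is at most
$$\Sigma=\sum_{\varepsilon,r,\mathbf s,\mathbf t}ZW.$$
Here $\mathbf s,\mathbf t$ run over generic markings of distinct typical integers. The integer $r$ runs over squarefree divisors of $s-t$ with $|r|\le\sqrt{2X}$ that have no non-small prime factor in common with $f(s)$. We no longer require the *pair* $(s,t)$ to be typical, which only adds nonnegative terms.

Let $\Sigma_0$ be the same sum with $w$ in place of $W$.

### 7.2. The main term

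Fix $s,t$ and the values $j(\mathbf s),j(\mathbf t)$. Call $p\in P(s)$ *forced* if its band index exceeds $j(\mathbf s)$, and likewise for $P(t)$. A forced prime of $P(s)$ must divide $\xi_s$.

Apart from a factor 2 at $q(\mathbf s)$, a prime $p\in P(s)$ contributes the following factor to $w$.

| | $p\nmid\xi_s$ | $p\mid\xi_s$ | sum |
|---|---|---|---|
| strong | $1/2$ | $1/4$ | $3/4$ |
| weak | $1$ | $1/2$ | $3/2$ |

So after summing over its allowed choices, each prime contributes $3/4$, multiplied by 2 if it is weak and by $1/3$ if it is forced.

The weak primes of $P(s)$ occupy at most $R-1-j(\mathbf t)$ bands. The forced primes of $P(t)$ occupy exactly $R-2-j(\mathbf t)$ bands. Since $s$ and $t$ are typical, the former outnumber the latter by at most $3\eta\ell$. The same holds with $s,t$ exchanged. Including the $L^{O(\eta)}$ remaining choices in the markings, we get
$$\sum_{\mathbf s,\mathbf t\text{ over }(s,t)}w\ll L^{O(\eta)}(3/4)^{\#P(s)+\#P(t)}\ll L^{-2\log(4/3)+O(\eta)}.\tag{9}$$

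The weight $w$ does not depend on $r$. Given $\varepsilon,\mathbf s,\mathbf t$, condition (Z) determines $v_p(r)$ wherever it applies. Hence $\sum_rZ\le2^{1+\nu(s,t)}$, where $\nu(s,t)$ counts the primes $p\mid s-t$ at which (Z) does not apply.

A prime $p$ is counted by $\nu(s,t)$ for $n_p$ classes of pairs modulo $p$. If $p$ is not medium, then $n_p=p$. If $p$ is medium, then $n_p=p/2+O(\sqrt p)$ by Weil's bound, since $f$ has odd degree. For $k\le2X$, each class of pairs modulo $k$ contains $O(X^2/k^2)$ of our pairs. Expanding $2^\nu$ as a sum over squarefree divisors $k$ gives
$$\sum_{s\ne t}2^{\nu(s,t)}\ll X^2\prod_{p\le2X}\Big(1+\frac{n_p}{p^2}\Big)\ll X^2L^{1/2+O(\eta)}.$$

With (9), this shows that $\Sigma_0$ satisfies the bound of Proposition 10. It remains to prove
$$\Sigma-\Sigma_0\ll\delta L^{O(1)}X^2.\tag{10}$$

### 7.3. Separating the variables

Fix $\varepsilon$ and the values $j(\mathbf s),j(\mathbf t)$. There are $O(1)$ choices. By inclusion–exclusion,
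$$Z=\sum_{k\mid s-t}\mu(k)Z_k,$$
where $k$ runs over products of distinct medium primes, and $Z_k$ indicates that (Z) applies and fails at every $p\mid k$.

Any such $k>X^{1/10}$ has $\omega(k)\ge L^\eta/10$. These $k$ therefore contribute
$$\ll L^{O(1)}2^{-L^\eta/10}\sum_{s\ne t}6^{\omega(s-t)}\ll\delta X^2$$
to $\Sigma-\Sigma_0$, and we discard them. We may then allow $s=t$, at a cost of $X^{8/5}L^{O(1)}$.

Fix $r$ and $k$, and put $M=\operatorname{lcm}(|r|,k)\ll X^{3/5}$. Split the sum into classes $s\equiv t\equiv a\pmod M$. A class can contribute only if
$$\text{no non-small prime divides both }M\text{ and }f(a).\tag{11}$$

On such a class, $Z_k$ depends only on the products $\big(\frac{\xi_s}p\big)\big(\frac{\xi_t}p\big)$ for $p\mid k$. So it is a sum of at most $2^{\omega(k)}$ functions $u(\mathbf s)v(\mathbf t)$ with $|u|,|v|\le1$. We will show, for any such $u,v$, that
$$\sum_{\substack{\mathbf s,\mathbf t\\ s\equiv t\equiv a\ (M)}}u(\mathbf s)v(\mathbf t)(W-w)\ll\delta L^{O(1)}\frac{X^2}{M^2}.\tag{12}$$
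This implies (10), because there are at most $M$ classes $a$ and
$$\sum_{r,k}\frac{2^{\omega(k)}}M\ll\prod_{p\le X}\Big(1+\frac5p\Big)=L^{O(1)}.$$

### 7.4. Proof of (12)

Expand the factors of $W$ belonging to $P(s)$. In each term, a prime $p$ contributes either no symbol involving $\mathbf t$, or one symbol $\psi_{\mathfrak p}(\tau(\mathbf t))$. The *type* $\tau$ is one of
$$\alpha_t,\qquad\xi_t,\qquad\xi_t\alpha_t,\qquad\pi_t\xi_t,\qquad\pi_t\alpha_t.$$
The product of (D1) and (D2) has type $\pi_t^{1-\varepsilon}\alpha_t$. The type $\pi_t\alpha_t$ occurs only at strong primes.

A *pattern* $\kappa$ is a set of at most $2\ell$ pairs $(\mathfrak p,\tau)$, where the $\mathfrak p$ are unramified degree-one primes above distinct medium primes. Let $n(\kappa)$ be the product of those rational primes, and put $\Psi_\kappa(\mathbf t)=\prod_\kappa\psi_{\mathfrak p}(\tau(\mathbf t))$. Then
$$n(\kappa)=X^{o(1)},\qquad\sum_\kappa\frac1{n(\kappa)}\le\prod_{p\le X}\Big(1+\frac{5m}p\Big)=L^{O(1)}.\tag{13}$$

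Expanding both halves of $W$ gives
$$W=\sum_{\kappa_1,\kappa_2}\lambda_1(\mathbf s,\kappa_1)\Psi_{\kappa_1}(\mathbf t)\,\lambda_2(\mathbf t,\kappa_2)\Psi_{\kappa_2}(\mathbf s),\qquad|\lambda_1|,|\lambda_2|\le1.$$
The coefficient $\lambda_1$ does not depend on $\mathbf t$, because $r$, $\varepsilon$ and $j(\mathbf t)$ are fixed. Likewise $\lambda_2$ does not depend on $\mathbf s$. The term with both patterns empty is $w$.

If $\lambda_1(\mathbf s,\kappa)\ne0$, then every prime of $\kappa$ divides $\pi_s$. So $s$ lies in one class modulo $n(\kappa)$. If also $s\equiv a\pmod M$, then (11) makes $n(\kappa)$ coprime to $M$. Therefore
$$\sum_{\mathbf s:\ s\equiv a\ (M)}|\lambda_1(\mathbf s,\kappa)|\ll\frac{L^{O(1)}X}{Mn(\kappa)}.\tag{14}$$
The same bound holds for $\lambda_2$.

We treat the terms with $\kappa_1\ne\emptyset$. The terms with only $\kappa_2$ nonempty are handled by exchanging $s$ and $t$.

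Write $\kappa_1=\kappa'\cup\{(\mathfrak p,\tau)\}$, where $\mathfrak p$ has the largest norm. Fix $\kappa'$, $\kappa_2$, $\tau$ and the band $B_i$ containing $p$. Sum over $\mathbf s$ first and use (14). The contribution to (12) is
$$\ll\frac{L^{O(1)}X}{Mn(\kappa')}\sum_{\mathbf t:\ t\equiv a\ (M)}|\lambda_2(\mathbf t,\kappa_2)|\,\Big|\sum_{\mathfrak p}\frac{a_{\mathfrak p}\psi_{\mathfrak p}(\tau(\mathbf t))}p\Big|,\tag{15}$$
where the coefficients satisfy $|a_{\mathfrak p}|\le1$ and do not depend on $\mathbf t$.

Every $\tau(\mathbf t)$ lies in $\mathcal A$. Let $\mathcal E$ be the exceptional set of Lemma 9 for these coefficients. The markings with $\tau(\mathbf t)\notin\mathcal E$ contribute
$$\ll\frac{\delta L^{O(1)}X}{Mn(\kappa_2)}\tag{16}$$
to the sum over $\mathbf t$. We show that the others satisfy the same bound. Put $Y=\exp(L^{1-i\eta+\eta})$, and note that $Y\le z_1$ because $i\ge2$.

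**Claim.** *For every $\mathbf t$ contributing to (15), there is a prime $q>Y$ such that $q\mid f(t)$, $q\nmid Mn(\kappa_2)$, and $\tau(\mathbf t)$ has odd valuation at some prime above $q$.*

For the first four types, take a large prime $q\mid\xi_t$. It exists because $\mathbf t$ is generic. It does not divide $n(\kappa_2)$, whose prime factors are medium. The class $\alpha_t$ has odd valuation at $(q,\pi_t)$. That prime is unramified of degree one, so there is another prime $\mathfrak q'$ above $q$. At $\mathfrak q'$, the valuation of $\xi_t$ is odd, and those of $\alpha_t$ and $\pi_t$ are even. This covers $\xi_t$, $\xi_t\alpha_t$ and $\pi_t\xi_t$.

For the type $\pi_t\alpha_t$, the prime $p$ is strong, so $j(\mathbf t)\ge R+1-i\ge3$. Thus $q=q(\mathbf t)$ exists and exceeds $Y$. At $(q,\pi_t)$, the valuation of $\pi_t$ is 1 and that of $\alpha_t$ is even. Also $q\nmid n(\kappa_2)$, because we discarded the condition at $q(\mathbf t)$.

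In both cases $q\nmid M$ by (11). This proves the claim.

If $\tau(\mathbf t)\in\mathcal E$, the prime $q$ of the claim belongs to a set of $O(\ell\,\#\mathcal E)$ primes determined by $\mathcal E$. For each such $q$, the integer $t$ lies in at most $m$ classes modulo $Mn(\kappa_2)q$. Since $Mn(\kappa_2)Y\le X$, the number of these markings is
$$\ll L^{O(1)}\frac{\#\mathcal E}{Y}\cdot\frac X{Mn(\kappa_2)}.$$
Lemma 9 gives $\#\mathcal E/Y\le\delta$. The innermost sum in (15) is always $O(\ell)$. So these markings also satisfy (16).

Hence (15) is
$$\ll\frac{\delta L^{O(1)}X^2}{M^2\,n(\kappa')\,n(\kappa_2)}.$$
Summing over $\kappa',\kappa_2,\tau,i$ with (13) proves (12). This completes the proofs of Proposition 10, Theorem 4, and Theorems A and B. ∎
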